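\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\Int}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Aut}{\mathrm{Aut}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\begin{document}
\begin{center}
{\LARGE \bf Every Sufficiently Large Integer Is\\[1mm] the Number of Groups of Some Order}\vspace{4mm}

Claude. Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\bf Abstract.}
Let $f(n)$ be the number of groups of order $n$, up to isomorphism. A conjecture of Dennis, and of Conway, Dietrich and O'Brien, states that $f$ takes every positive integer value. We prove that it takes all but finitely many. More precisely, every sufficiently large integer $N$ is equal to $f(n)$ for an odd integer $n$ that has six prime divisors and is bounded by a fixed power of $N$. The proof uses Le Gall's classification of coprime cyclic extensions to find a family of orders on which $f$ is a linear function of three independent primes. A Vinogradov-type theorem then shows that this function represents every large integer.
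\end{quotation}

\section{Introduction}
For a positive integer $n$, let $f(n)$ denote the number of isomorphism classes of groups of order $n$. The surjectivity problem asks whether every positive integer is a value of $f$. It is discussed in the monograph of Blackburn, Neumann and Venkataraman \cite{BNV}. A positive answer has been conjectured by Dennis and by Conway, Dietrich and O'Brien \cite{CDO}, where it is called the gnu-hunting conjecture. The size of $f$ is now well understood, through the classical work of Higman \cite{Higman}, Sims \cite{Sims} and Pyber \cite{Pyber} and the recent sharp estimates of Li and Qiao \cite{LiQiao} and of Su and Xia \cite{SuXia}. Such estimates, however, cannot tell whether a given integer is attained.

What is known about the values of $f$ comes from exact formulas for special orders. The main one is H\"older's formula for square-free $n$ \cite{Holder}. Formulas are also available for orders with few prime factors \cite{Western,DEP}. They give infinite families of values, such as $p+2$ and $(p+9)/2$ for every odd prime $p$. Working with square-free orders, Dennis has verified the conjecture by computer up to $10^7$ (see \cite{BNV,CDO}). We are not aware of an earlier proof even that the values of $f$ have positive density.

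A natural plan is to realize a sum of three primes as a value of $f$. The obstacle is that $f(n_1n_2)\ge f(n_1)f(n_2)$ for coprime $n_1$ and $n_2$, so that unrelated sources of groups multiply instead of adding. In this paper we find orders with three sources of groups that exclude each other, although the three primes that control them can be chosen independently. These orders are defined as follows.

\begin{definition}\label{def_adm}
A triple $(p_1,p_2,p_3)$ of distinct primes larger than $7$ is admissible if
\begin{itemize}
\item[(i)] $p_i$ does not divide $p_j-1$ for any $i$ and $j$; and
\item[(ii)] $p_1\not\equiv1\bmod 7$, $\;p_2\not\equiv 1\bmod 7$ and $p_3\equiv 1\bmod 42$.
\end{itemize}
A completion of such a triple is a pair of primes $(q,r)$ with $\max(p_1,p_2,p_3)<q<r$ whose multiplicative orders are as in the following table.
\[
\begin{array}{l|ccccc}
\textrm{modulus}&7&p_1&p_2&p_3&q\\ \hline
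\textrm{order of }q&>2&1&2&2&\\
\textrm{order of }r&>3&>3&2&3&>3
\end{array}
\]
\end{definition}

We count the groups of the corresponding order exactly.

\begin{theorem}\label{theorem_formula}
If $(p_1,p_2,p_3)$ is admissible and $(q,r)$ is a completion of it, then
\[
f(7p_1p_2p_3q^2r^3)=121+15\,\frac{p_1-1}{2}+12\,\frac{p_2-1}{2}+4\,\frac{p_3-1}{6}.
\]
\end{theorem}

Every admissible triple has a completion, and the right-hand side has no congruence obstruction. This leads to our main result.

\begin{theorem}\label{theorem_main}
There are absolute constants $N_0$ and $c$ such that, for every integer $N\ge N_0$, there is an integer $n\le N^c$ with exactly $N$ isomorphism classes of groups of order $n$. One can take $n$ of the form $7p_1p_2p_3q^2r^3$, with six distinct odd prime divisors.
\end{theorem}

Thus the conjecture holds with at most finitely many exceptions. We do not compute $N_0$, so the full conjecture remains undecided for a finite set of integers. Our orders are not square-free, and we prove nothing about the stronger version in which $n$ is required to be square-free. Since different values of $N$ need different orders, the exponent $c$ cannot be smaller than $1$. A polynomial bound on $n$ is therefore the best kind of bound possible.

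The proof is organized as follows. In Section~\ref{section_decomposition} we show that, apart from a direct factor, every group of the order in Theorem~\ref{theorem_formula} is an extension of a nilpotent group of order $q^2r^3$ by a cyclic group of coprime order. In Section~\ref{section_conjugacy} we count these extensions. Each of the primes $p_i$ has about $p_i$ inequivalent ways of acting, up to a constant factor. But a large family of actions of $p_1$ needs a split torus of $GL_2(q)$, while those of $p_2$ and $p_3$ need a nonsplit torus. Moreover $p_2$ and $p_3$ need different tori of $GL_3(r)$. Hence no product $p_ip_j$ appears in the count. In Section~\ref{section_construction} we solve the resulting linear equation in primes.\vspace{2mm}

\noindent{\bf Remark.}
Our counting method is taken from Le Gall's isomorphism test for coprime cyclic extensions of abelian groups \cite{LeGall}. It has two steps. First, such an extension is determined by one automorphism, up to conjugation and taking powers. Second, by Hall's theorem, conjugacy of automorphisms of coprime order can be decided after passing to matrices over a finite field. Criteria of the first kind go back to Taunt \cite{Taunt}, and the second step generalizes an argument of Pomfret \cite{Pomfret}. The appendix of \cite{LeGall} already uses the two steps to count the groups $\Int_{3^i}^k\rtimes\Int_4$. We need them for nonabelian Sylow subgroups too, so we include the short proofs (Propositions \ref{prop_lift} and \ref{prop_class}). The use of Dirichlet's theorem to prescribe the divisibility relations between primes is standard in this subject and underlies the computations of Dennis. What is new here is the choice of orders that makes the count additive, and the resulting link with the three primes theorem.

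\section{Preliminaries}\label{section_prelim}
All groups are finite. We write $\Int_m$ for the integers modulo $m$, $\Int_m^*$ for its group of units, $\F_\ell$ for the field of prime order $\ell$, and $\Phi(P)$ for the Frattini subgroup of a group $P$. We use the following classical facts (see for example \cite{Gorenstein}).
\begin{itemize}
\item[(F1)] (Burnside) If $\ell$ is the smallest prime divisor of $\abs{G}$ and the Sylow $\ell$-subgroups of $G$ are cyclic, then $G$ has a normal $\ell$-complement. Such a complement is characteristic.
\item[(F2)] (Schur--Zassenhaus) A normal subgroup whose order is coprime with its index has a complement.
\item[(F3)] (Hall) In a solvable group, Hall subgroups of the same order are conjugate.
\item[(F4)] (Burnside, Hall) If $P$ is an $\ell$-group, the automorphisms of $P$ that act trivially on $P/\Phi(P)$ form an $\ell$-group.
\item[(F5)] If $m$ is square-free and no prime divisor of $m$ is congruent to $1$ modulo another one, then every group of order $m$ is cyclic.
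\end{itemize}
The groups of order $q^2$ are $\Int_{q^2}$ and $\Int_q^2$. For an odd prime $r$ there are five groups of order $r^3$. They are $\Int_r^3$, $\Int_{r^2}\times\Int_r$, $\Int_{r^3}$, the nonabelian group $E$ of exponent $r$, and the nonabelian group of exponent $r^2$.

We also need two results on primes.

\begin{theorem}[Linnik \cite{Linnik}]\label{theorem_linnik}
There is an absolute constant $c_0$ such that, for all coprime integers $a$ and $M\ge2$, some prime congruent to $a$ modulo $M$ is at most $M^{c_0}$.
\end{theorem}

The second result is a general form of Vinogradov's three primes theorem \cite{Vinogradov}. We quote it from Green and Tao \cite[Corollary 1.7]{GreenTao}, in the special case of three forms in two variables. Here $\Lambda$ is the von Mangoldt function.

\begin{theorem}\label{theorem_three}
Fix $L>0$. Let $\psi_1,\psi_2,\psi_3:\Int^2\to\Int$ be affine-linear forms whose linear parts are pairwise linearly independent. Suppose that the coefficients of the linear parts are at most $L$, and the constant terms at most $LX$, in absolute value. Let $B\subseteq[-X,X]^2$ be a convex body on which the three forms are positive. Then, as $X\to\infty$,
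\[
\sum_{z\in B\cap\Int^2}\Lambda(\psi_1(z))\Lambda(\psi_2(z))\Lambda(\psi_3(z))=\mathrm{area}(B)\prod_{\ell\ \mathrm{prime}}\beta_\ell+o(X^2),
\]
where the error term is uniform for fixed $L$, and
\[
\beta_\ell=\frac{\ell}{(\ell-1)^3}\cdot\#\{z\in\F_\ell^2 : \psi_1(z)\psi_2(z)\psi_3(z)\neq0\}.
\]
\end{theorem}

\section{Decomposing the Groups}\label{section_decomposition}
In this section and the next, we fix an admissible triple $(p_1,p_2,p_3)$ and a completion $(q,r)$.

\begin{lemma}\label{lemma_dec}
Let $m$ be a divisor of $7p_1p_2p_3$ and let $G$ be a group of order $mq^2r^3$. Then $G=(Q\times R)\rtimes H$, where $\abs{Q}=q^2$, $\abs{R}=r^3$ and $\abs{H}=m$. If $7$ does not divide $m$, then $H$ is cyclic.
\end{lemma}
\begin{proof}
The prime divisors of $m$ are smaller than $q$ and $r$, and each divides $\abs{G}$ exactly once. Applying (F1) to them in increasing order gives a normal subgroup $K$ of order $q^2r^3$.

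The number of Sylow $q$-subgroups of $K$ divides $r^3$ and is $1$ modulo $q$. Since $r$ has order larger than $3$ modulo $q$, this number is $1$. The number of Sylow $r$-subgroups divides $q^2$ and is $1$ modulo $r$. Since $r>q+1$, the prime $r$ does not divide $q^2-1$, so this number is also $1$. Hence $K=Q\times R$. A complement $H$ exists by (F2). The last assertion follows from (F5) and condition (i) of Definition \ref{def_adm}.
\end{proof}

We now remove the prime $7$.

\begin{proposition}\label{prop_seven}
$f(7p_1p_2p_3q^2r^3)=f(p_1p_2p_3q^2r^3)+f(p_1p_2q^2r^3)$.
\end{proposition}
\begin{proof}
Let $G=K\rtimes H$ be a group of order $7p_1p_2p_3q^2r^3$, with $K=Q\times R$ as in Lemma \ref{lemma_dec}. By (F1) and (F5) we can write $H=(C_1\times C_2\times C_3)\rtimes\gen{y}$, where $\abs{C_i}=p_i$ and $y$ has order $7$. By condition (ii), the element $y$ centralizes $C_1$ and $C_2$.

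By (F4), every prime divisor of $\abs{\Aut(K)}=\abs{\Aut(Q)}\abs{\Aut(R)}$ divides $\abs{GL_2(q)}\abs{GL_3(r)}$. The first column of the table in Definition \ref{def_adm} shows that $7$ is not such a prime. Hence $y$ centralizes $K$.

If $y$ also centralizes $C_3$, then $G\cong\Int_7\times G_1$ with $\abs{G_1}=p_1p_2p_3q^2r^3$. Otherwise $C_3=[C_3,\gen{y}]$. The centralizer of $K$ is normal in $G$ and contains $y$, so it then contains $C_3$. In this case $G\cong D\times G_2$, where $D=C_3\gen{y}$ is the unique nonabelian group of order $7p_3$ and $G_2=KC_1C_2$ has order $p_1p_2q^2r^3$.

Conversely, every choice of $G_1$ or $G_2$ gives a group of the required order. The group $D$ exists because $p_3\equiv1\bmod7$. The two cases are disjoint, since the center of $G$ has an element of order $7$ only in the first. Finally, $G_1$ and $G_2$ are normal Hall subgroups, so their isomorphism types are determined by $G$.
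\end{proof}

\section{Counting Actions up to Conjugacy}\label{section_conjugacy}
We now compute the two terms of Proposition \ref{prop_seven}. Throughout this section $m$ is either $p_1p_2p_3$ or $p_1p_2$.

\subsection{Reduction to matrices}
Let $P$ be an $\ell$-group, where $\ell\in\{q,r\}$. Let $\Psi:\Aut(P)\to GL(P/\Phi(P))$ be the natural homomorphism and let $V(P)$ be its image. The following is the analogue of \cite[Proposition 4.2]{LeGall}.

\begin{proposition}\label{prop_lift}
The map $\Psi$ induces a bijection between the conjugacy classes of elements of order dividing $m$ in $\Aut(P)$ and those in $V(P)$.
\end{proposition}
\begin{proof}
The kernel $O$ of $\Psi$ is an $\ell$-group by (F4), and $\ell$ does not divide $m$. If $v\in V(P)$ has order dividing $m$, then $\Psi^{-1}(\gen{v})$ splits over $O$ by (F2). So $v$ has a preimage of the same order, which proves surjectivity.

Let $\alpha,\beta\in\Aut(P)$ have orders dividing $m$ and have conjugate images. After conjugating $\beta$, we may assume that $\Psi(\alpha)=\Psi(\beta)$. Then $\gen{\alpha}$ and $\gen{\beta}$ are Hall subgroups of the same order in the solvable group $O\gen{\alpha}$. By (F3) there are $x\in O$ and an integer $j$ with $x\beta x^{-1}=\alpha^j$. Applying $\Psi$ gives $\Psi(\alpha)=\Psi(\alpha^j)$. Since $\Psi$ is injective on $\gen{\alpha}$, we obtain $x\beta x^{-1}=\alpha$.
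\end{proof}

Fix a primitive $m$-th root of unity $\zeta$ in an algebraic closure of $\F_\ell$. A matrix in $GL_k(\ell)$ of order dividing $m$ has eigenvalues $\zeta^{e_1},\ldots,\zeta^{e_k}$. We call the multiset $\{e_1,\ldots,e_k\}$ of elements of $\Int_m$ its \emph{spectrum}.

Such a matrix is semisimple, so its conjugacy class is determined by its spectrum. The spectrum is invariant under multiplication by $\ell$. Conversely, every invariant multiset of size $k$ is a spectrum: take a block diagonal matrix with one companion matrix for each orbit of multiplication by $\ell$, repeated according to its multiplicity. Raising a matrix to the power $u$ multiplies its spectrum by $u$.

\subsection{The possible actions}
\begin{definition}
A $q$-type is a pair consisting of one of the two groups $Q$ of order $q^2$ and a conjugacy class of elements of order dividing $m$ in $\Aut(Q)$. An $r$-type is defined in the same way for the five groups $R$ of order $r^3$. A unit $u\in\Int_m^*$ acts on types by raising automorphisms to the power $u$.
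\end{definition}

We write the elements of $\Int_m$ as triples $(a,b,c)\in\F_{p_1}\times\F_{p_2}\times\F_{p_3}$. When $m=p_1p_2$ the third coordinate is to be ignored. Let $\omega\in\F_{p_3}^*$ be the residue of $r$, which has order $3$.

\begin{lemma}\label{lemma_q}
The $q$-types, described by their spectra, form two disjoint families.
\begin{itemize}
\item[(Q1)] $Q=\Int_{q^2}$ with spectrum $\{(a,0,0)\}$, or $Q=\Int_q^2$ with spectrum $\{(a,0,0),(a',0,0)\}$ and $a\ne a'$.
\item[(Q2)] $Q=\Int_q^2$ with spectrum $\{(a,b,c),(a,-b,-c)\}$, where $(a,b,c)$ is arbitrary.
\end{itemize}
\end{lemma}
\begin{proof}
We have $V(\Int_{q^2})=GL_1(q)$ and $V(\Int_q^2)=GL_2(q)$, so by Proposition \ref{prop_lift} we only have to list the invariant multisets of sizes $1$ and $2$. Multiplication by $q$ sends $(a,b,c)$ to $(a,-b,-c)$. Its fixed points are the triples $(a,0,0)$, and its other orbits have size $2$. A multiset consisting of one fixed point taken twice is listed in (Q2), with $b=c=0$.
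\end{proof}

\begin{lemma}\label{lemma_r}
The $r$-types form three disjoint families, the last of which occurs only for $m=p_1p_2p_3$.
\begin{itemize}
\item[(R1)] Any of the five groups, with the identity automorphism.
\item[(R2)] $R=E$ with spectrum $\{(0,b,0),(0,-b,0)\}$, or $R=\Int_r^3$ with these two elements together with $(0,0,0)$. Here $b\neq0$.
\item[(R3)] $R=\Int_r^3$ with spectrum $\{(0,0,c),(0,0,\omega c),(0,0,\omega^2c)\}$ and $c\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose first that $R$ has exponent larger than $r$. If $R$ is cyclic, then $V(R)\le GL_1(r)$. Otherwise $R/\Phi(R)$ has dimension $2$, and the elements $x$ with $x^r=1$ form a characteristic subgroup of index $r$. So $V(R)$ fixes a line. In all these cases $\abs{V(R)}$ divides $r(r-1)^2$, which is coprime with $m$. By Proposition \ref{prop_lift}, only the identity automorphism occurs.

For the other two groups we have $V(\Int_r^3)=GL_3(r)$ and $V(E)=GL_2(r)$. The second equality holds because $E$ is the free group of rank $2$ among the groups of exponent $r$ and class at most $2$. It remains to find the orbits of size at most $3$ of multiplication by $r$. The orbit of $(a,b,c)$ has more than three elements if $a\ne0$. It has six elements if $a=0$ and both $b$ and $c$ are nonzero. So the orbits of size at most $3$ are $\{(0,0,0)\}$, the pairs in (R2) and the triples in (R3). The lemma follows.
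\end{proof}

\subsection{Counting the extensions}
The next statement is the analogue of \cite[Proposition 5.1]{LeGall}.

\begin{proposition}\label{prop_class}
The number $f(mq^2r^3)$ is the number of orbits of $\Int_m^*$ on the pairs formed by a $q$-type and an $r$-type.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma_dec}, a group of order $mq^2r^3$ has the form $K\rtimes\gen{y}$, where $K=Q\times R$ and $y$ has order $m$. The group $K$ is its unique subgroup of order $q^2r^3$. The element $y$ acts on $K$ by an automorphism of order dividing $m$, and every such automorphism occurs.

Consider two such groups $K\rtimes\gen{y_1}$ and $K\rtimes\gen{y_2}$, with automorphisms $\alpha_1$ and $\alpha_2$. We claim that they are isomorphic if and only if $\theta\alpha_1\theta^{-1}=\alpha_2^u$ for some $\theta\in\Aut(K)$ and $u\in\Int_m^*$.

Given $\theta$ and $u$, the map $xy_1^j\mapsto\theta(x)y_2^{uj}$ is an isomorphism. Conversely, an isomorphism maps $K$ to $K$. The groups are solvable, so by (F3) we can compose it with an inner automorphism and assume that it maps $\gen{y_1}$ onto $\gen{y_2}$. It then maps $y_1$ to $y_2^u$ for a unit $u$, and its restriction $\theta$ to $K$ satisfies $\theta\alpha_1\theta^{-1}=\alpha_2^u$.

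The proposition follows from the claim, because $\Aut(K)=\Aut(Q)\times\Aut(R)$.
\end{proof}

From now on we write
\[
x_1=\frac{p_1-1}{2},\qquad x_2=\frac{p_2-1}{2},\qquad x_3=\frac{p_3-1}{6}.
\]

\begin{proposition}\label{prop_count}
We have
\[
f(p_1p_2p_3q^2r^3)=76+8x_1+8x_2+4x_3
\quad\textrm{and}\quad
f(p_1p_2q^2r^3)=45+7x_1+4x_2.
\]
\end{proposition}
\begin{proof}
Take first $m=p_1p_2p_3$, and let $U=\F_{p_1}^*\times\F_{p_2}^*\times\F_{p_3}^*$ be the group of units. It has $5$, $2$ and $1$ orbits on the families (R1), (R2) and (R3) respectively. We split the pairs of Proposition \ref{prop_class} according to their $q$-type.\vspace{1mm}

\noindent\emph{Pairs with $q$-type in (Q1).}
Only the factor $\F_{p_1}^*$ of $U$ moves these $q$-types, and this factor fixes every $r$-type. So the number of orbits on pairs is the product of the numbers of orbits on (Q1) and on the $r$-types.

For $Q=\Int_{q^2}$ there are two orbits, according to whether $a=0$. For $Q=\Int_q^2$, an ordered pair $(a,a')$ with $a\neq a'$ is determined up to scaling by the ratio $a'/a$. This ratio takes the $p_1$ values in $(\F_{p_1}\cup\{\infty\})\setminus\{1\}$. Exchanging $a$ and $a'$ inverts the ratio and fixes only the value $-1$, which leaves $(p_1+1)/2=x_1+1$ orbits. Hence (Q1) has $x_1+3$ orbits, and this case contributes $8(x_1+3)$.\vspace{1mm}

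\noindent\emph{Pairs with $q$-type in (Q2).}
These $q$-types are the orbits of the unit $\epsilon=(1,-1,-1)$ on $\Int_m$. Fix a representative of an orbit of $r$-types, and let $S\le U$ be its stabilizer. The orbits of pairs lying over it correspond to the orbits of $S$ on (Q2), that is, to the orbits of $\gen{S,\epsilon}$ on $\Int_m$. In each case $\gen{S,\epsilon}$ is a product of subgroups of the three factors, so these orbits can be counted one coordinate at a time.
\[
\begin{array}{c|c|c|c}
\textrm{family}&\textrm{representatives}&\gen{S,\epsilon}&\textrm{orbits on }\Int_m\\ \hline
\textrm{(R1)}&5&\F_{p_1}^*\times\F_{p_2}^*\times\F_{p_3}^*&2\cdot2\cdot2\\[1mm]
\textrm{(R2)}&2&\F_{p_1}^*\times\{\pm1\}\times\F_{p_3}^*&2\cdot(x_2+1)\cdot2\\[1mm]
\textrm{(R3)}&1&\F_{p_1}^*\times\F_{p_2}^*\times\gen{-\omega}&2\cdot2\cdot(x_3+1)
\end{array}
\]
In the last row we used that $-\omega$ has order $6$. Adding the two cases gives
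\[
f(p_1p_2p_3q^2r^3)=8(x_1+3)+40+8(x_2+1)+4(x_3+1)=76+8x_1+8x_2+4x_3 .
\]

For $m=p_1p_2$ the argument is the same, without the family (R3) and without the third coordinate. There are now $7$ orbits of $r$-types, and we obtain
\[
f(p_1p_2q^2r^3)=7(x_1+3)+5\cdot(2\cdot2)+2\cdot\bigl(2\cdot(x_2+1)\bigr)=45+7x_1+4x_2.\qedhere
\]
\end{proof}

\noindent{\bf Example 4.1.}
The lists above can be compared with classical enumerations. Keeping only the primes $p_1$ and $q$, Lemma \ref{lemma_q} gives $(x_1+3)+2=(p_1+9)/2$ groups of order $p_1q^2$. Keeping only $r$ and one of $p_2$ and $p_3$, Lemma \ref{lemma_r} gives $7$ groups of order $p_2r^3$ and $6$ groups of order $p_3r^3$. These are the known values \cite{Western,DEP}.

\section{Our Construction}\label{section_construction}
The counting formula now follows at once.

\begin{proof}[Proof of Theorem \ref{theorem_formula}]
By Propositions \ref{prop_seven} and \ref{prop_count},
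\[
f(7p_1p_2p_3q^2r^3)=(76+8x_1+8x_2+4x_3)+(45+7x_1+4x_2)=121+15x_1+12x_2+4x_3.\qedhere
\]
\end{proof}

\noindent{\bf Remark 1.}
The first formula of Proposition \ref{prop_count} only takes values divisible by $4$. The purpose of the prime $7$ is to add the second formula to it, which removes this obstruction.\vspace{2mm}

It remains to choose the primes. We begin with $q$ and $r$.

\begin{lemma}\label{lemma_completion}
Every admissible triple has a completion $(q,r)$ with $q<r\le(p_1p_2p_3)^{c_1}$, where $c_1$ is an absolute constant.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem and Theorem \ref{theorem_linnik}, there is a prime $q\le(7p_1p_2p_3)^{c_0}$ with
\[
q\equiv2\bmod7,\qquad q\equiv1\bmod p_1,\qquad q\equiv-1\bmod p_2p_3.
\]
It is larger than each $p_i$, because $p_2-1$ and $p_3-1$ are not prime. Since $p_3\equiv1\bmod3$, there is an integer $\omega$ of order $3$ modulo $p_3$. In the same way we find a prime $r\le(7p_1p_2p_3q)^{c_0}$ with
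\[
r\equiv3\bmod7,\qquad r\equiv2\bmod p_1q,\qquad r\equiv-1\bmod p_2,\qquad r\equiv\omega\bmod p_3.
\]
The first congruence shows that $r\ne2$, and the second then gives $r>q$. Modulo $7$, the integers $2$ and $3$ have orders $3$ and $6$. Modulo any prime larger than $7$, the order of $2$ exceeds $3$. So all the conditions of Definition \ref{def_adm} hold.
\end{proof}

\begin{proposition}\label{prop_primes}
For every sufficiently large integer $N$ there is an admissible triple of primes smaller than $N$ such that $121+15x_1+12x_2+4x_3=N$.
\end{proposition}
\begin{proof}
Put $T=N-121$. Writing $x_3=7y$, we have to solve $15x_1+12x_2+28y=T$.\vspace{1mm}

\noindent\emph{A family of integer solutions.}
Let $A=\F_7\setminus\{0,3\}$. The sets $A$ and $T-5A$ have five elements each, so they meet in $\F_7$. Hence there are integers $0\le a<28$ and $0\le b<7$, both with residues in $A$, such that
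\[
a+5b\equiv T\bmod 7\qquad\textrm{and}\qquad a\equiv-T\bmod4.
\]
Then $y_0=(T-15a-12b)/28$ is an integer. For all $u,v\in\Int$, the triple
\[
(x_1,x_2,y)=(a+28u,\;b+7v,\;y_0-15u-3v)
\]
is a solution. The corresponding candidates for $p_1$, $p_2$ and $p_3$ are
\[
\psi_1=56u+2a+1,\qquad\psi_2=14v+2b+1,\qquad\psi_3=-630u-126v+42y_0+1.
\]
By the choice of $A$, the values of $\psi_1$ and $\psi_2$ are never $0$ or $1$ modulo $7$. Also $\psi_3\equiv1\bmod42$. So condition (ii) of Definition \ref{def_adm} always holds.\vspace{1mm}

\noindent\emph{The region.}
Put $Y=(6N-641)/85$. For all real $u$ and $v$ we have
\[
45\psi_1+36\psi_2+4\psi_3=85Y .
\]
Let $B$ be the rectangle defined by $\abs{\psi_1-Y}\le Y/100$ and $\abs{\psi_2-Y}\le Y/100$. On $B$ we have $\abs{\psi_3-Y}\le81Y/400$, so all three forms lie in $[3Y/4,5Y/4]$. For large $N$ the rectangle is contained in $[-N,N]^2$, and its area is at least a positive constant times $N^2$. The linear parts of the forms are fixed and pairwise independent, and their constant terms are at most $2N$ in absolute value. Thus Theorem \ref{theorem_three} applies with $X=N$ and $L=630$.\vspace{1mm}

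\noindent\emph{The local factors.}
Modulo $2$ and modulo $7$ the three forms are nonzero constants, so $\beta_2\ge1$ and $\beta_7\ge1$. Modulo $3$ we have $\psi_3=1$, while $\psi_1$ and $\psi_2$ exclude one value of $u$ and one value of $v$ respectively. So $\beta_3=3/2$.

For any other prime $\ell$, there are $\ell-1$ values of $u$ with $\psi_1\ne0$. For each of them, the conditions $\psi_2\neq0$ and $\psi_3\ne0$ exclude at most two values of $v$, since $\ell$ divides neither $14$ nor $126$. Hence
\[
\beta_\ell\ge\frac{\ell(\ell-2)}{(\ell-1)^2}=1-\frac{1}{(\ell-1)^2},
\qquad\textrm{and therefore}\qquad
\prod_\ell\beta_\ell\ge\prod_{k\ge2}\Bigl(1-\frac1{k^2}\Bigr)=\frac12 .
\]

\noindent\emph{Conclusion.}
For large $N$, the sum in Theorem \ref{theorem_three} is thus at least a positive constant times $N^2$. The points at which some $\psi_i$ is a proper prime power lie on $O(N^{1/2})$ lines. The points at which two of the forms are equal lie on three lines. Together these points contribute $O(N^{3/2}\log^3N)$ to the sum. So at some point of $B\cap\Int^2$ the three forms take distinct prime values $p_1,p_2,p_3$.

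These primes lie in $[3Y/4,5Y/4]$, so they are larger than $7$ and smaller than $N$. If $p_i$ divided the even number $p_j-1$, we would have $p_j>2p_i$, which is impossible in this interval. Hence condition (i) holds as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
For $N$ large enough, take the triple $(p_1,p_2,p_3)$ given by Proposition \ref{prop_primes} and the completion $(q,r)$ given by Lemma \ref{lemma_completion}. Put $n=7p_1p_2p_3q^2r^3$. Then $f(n)=N$ by Theorem \ref{theorem_formula}, and $n\le7N^{3+15c_1}\le N^{4+15c_1}$.
\end{proof}

\noindent{\bf Remark 2.}
Theorem \ref{theorem_formula} and Lemma \ref{lemma_completion} hold for every admissible triple, however small. To certify that a particular $N$ is a value of $f$, it is therefore enough to exhibit an admissible triple with $45p_1+36p_2+4p_3=6N-641$. For example, the triple $(11,13,43)$ certifies $N=296$.

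\begin{thebibliography}{99}
\bibitem{BNV} S.~R. Blackburn, P.~M. Neumann and G.~Venkataraman. \emph{Enumeration of Finite Groups}. Cambridge University Press, 2007.
\bibitem{CDO} J.~H. Conway, H.~Dietrich and E.~A. O'Brien. Counting groups: gnus, moas, and other exotica. \emph{Math. Intelligencer} 30(2), 2008.
\bibitem{DEP} H.~Dietrich, B.~Eick and X.~Pan. Groups whose orders factorise into at most four primes. \emph{J. Symbolic Comput.} 108:23--40, 2022.
\bibitem{Gorenstein} D.~Gorenstein. \emph{Finite Groups}. Second edition, Chelsea, 1980.
\bibitem{GreenTao} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.} 171:1753--1850, 2010.
\bibitem{Higman} G.~Higman. Enumerating $p$-groups. I: Inequalities. \emph{Proc. London Math. Soc.} 10:24--30, 1960.
\bibitem{Holder} O.~H\"older. Die Gruppen mit quadratfreier Ordnungszahl. \emph{Nachr. Ges. Wiss. G\"ottingen}, 211--229, 1895.
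\bibitem{LeGall} F.~Le Gall. Efficient isomorphism testing for a class of group extensions. arXiv:0812.2298, 2008.
\bibitem{LiQiao} Y.~Li and Y.~Qiao. From almost tight $p$-group enumeration to $2$-group domination among finite groups. arXiv:2610.14509, 2026.
\bibitem{Linnik} Yu.~V. Linnik. On the least prime in an arithmetic progression, I and II. \emph{Mat. Sbornik} 15(57), 1944.
\bibitem{Pomfret} J.~Pomfret. Similarity of matrices over finite rings. \emph{Proc. Amer. Math. Soc.} 37:421--422, 1973.
\bibitem{Pyber} L.~Pyber. Enumerating finite groups of given order. \emph{Ann. of Math.} 137:203--220, 1993.
\bibitem{Sims} C.~C. Sims. Enumerating $p$-groups. \emph{Proc. London Math. Soc.} 15:151--166, 1965.
\bibitem{SuXia} N.~Su and B.~Xia. Almost all finite groups are $2$-groups of class two. arXiv:2610.11092, 2026.
\bibitem{Taunt} D.~R. Taunt. Remarks on the isomorphism problem in theories of construction of finite groups. \emph{Proc. Cambridge Philos. Soc.} 51:16--24, 1955.
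\bibitem{Vinogradov} I.~M. Vinogradov. Representation of an odd number as a sum of three primes. \emph{Dokl. Akad. Nauk SSSR} 15:291--294, 1937.
\bibitem{Western} A.~E. Western. Groups of order $p^3q$. \emph{Proc. London Math. Soc.} 30:209--263, 1899.
\end{thebibliography}
\end{document}
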